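\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage{a4wide}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmtriv}{Theorem (triviality criterion)}
\newtheorem*{thmsplit}{Theorem (splitting criteria)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathscr V}
\newcommand{\cW}{\mathscr W}
\newcommand{\cL}{\mathscr L}
\newcommand{\cG}{\mathscr G}
\newcommand{\cH}{\mathscr H}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\PP}{\mathbb P}
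\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\Lot}{\otimes^{\mathbf L}}
\newcommand{\RG}{\mathbf R\Gamma_{\fm}}
\newcommand{\ges}{\geqslant}
\newcommand{\les}{\leqslant}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\CH}{CH}

\begin{document}

\title[Local Lefschetz theorem and splitting criteria]
{The local Lefschetz theorem in arbitrary rank\\ and splitting criteria for vector bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for vector bundles of arbitrary rank, the strengthening of Grothendieck's local Lefschetz theorem which Koll\'ar conjectured for line bundles. On the punctured spectrum of an excellent local ring of depth at least three and pure dimension at least four, a vector bundle which is trivial along a Cartier divisor is trivial. There is no further condition on the characteristic or on the singularities, and both bounds are optimal. As a consequence, Horrocks' restriction criterion holds on every polarized variety of dimension at least three with $H^1_*(\cO)=0$.

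We also show that the plane in Horrocks' criterion can be replaced by any surface: a vector bundle on $\PP^n$ splits as soon as its restriction to one irreducible surface is a direct sum of line bundles $\cO(a)$. On a complete intersection of codimension $c$, any subvariety of dimension $c+2$ can be used.
\end{abstract}

\maketitle

\section*{Introduction}

By a theorem of Horrocks \cite{Ho}, the splitting of a vector bundle on $\PP^n$ is detected by its restriction to a plane. The usual proof lifts the splitting from a divisor to the ambient variety, and the obstructions lie in the first cohomology groups of line bundles on the divisor. The generalizations of Bakhtary \cite{Ba} and Halic \cite{Ha} to a prescribed test divisor impose hypotheses which make these groups vanish. In terms of the ambient variety, this typically requires the vanishing of both $H^1$ and $H^2$ of line bundles (the `$2$-split' condition of \cite{Ha}). The condition on $H^2$ is removed in \cite{Ha} for a very general divisor, which depends on the bundle. For test subvarieties of higher codimension, such as zero loci of sections, one needs positivity assumptions on the normal bundle (cf.\ \cite{Ha2}).

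The same issue has been studied in a local form. Let $(A,\fm)$ be a Noetherian local ring and $f\in\fm$ a non-zero-divisor. Let $U$ and $U_0$ be the punctured spectra of $A$ and $A/fA$. Grothendieck \cite[XI.3.16]{SGA2} proved that a line bundle on $U$ which is trivial on $U_0$ is trivial, provided $\depth A\ges4$. This hypothesis includes the vanishing of $H^1(\cO_U)$ and $H^2(\cO_U)$, and the argument works in any rank. Motivated by the moduli of higher dimensional varieties, Koll\'ar \cite[Problem 1.2]{Ko1} conjectured that, for line bundles, $\depth A\ges3$ is enough when $\dim A\ges4$. Bhatt and de Jong \cite{BdJ} proved this for normal rings of characteristic zero; more general versions are in \cite{Ko2} and \cite[Tag 0F2B]{St}. In higher rank, it is shown in \cite{BdJ} that, for $A$ excellent, normal and of positive characteristic, the bundle becomes trivial on a finite cover.

Our main result is that the statement holds in every rank.

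\begin{thmtriv}
Let $(A,\fm)$ be a Noetherian local ring with $\depth A\ges3$, such that all the irreducible components of $\Spec\hat A$ have dimension at least four. Let $f\in\fm$ be a non-zero-divisor. For any vector bundle $\cV$ on $U$, one has
$$
[\;\cV\text{ is trivial}\;\Leftrightarrow\;\cV_{U_0}\text{ is trivial}\;].
$$
\end{thmtriv}

If $A$ is excellent, the dimension condition can be checked on $\Spec A$. The ring may be non-reduced or of mixed characteristic. Neither of the two bounds can be lowered (cf.\ Remark \ref{rmk:sharp}). The theorem implies that, in one-parameter families, local freeness is automatic in codimension three (cf.\ Corollary \ref{cor:extend}). Applied to affine cones, it gives part (a) of the next result.

\begin{thmsplit}
Let $X$ be a projective scheme over an algebraically closed field of any characteristic, $\cO_X(1)$ an ample line bundle, $\cV$ a vector bundle on $X$, and $Y\subset X$ a closed subscheme. The equivalence
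$$
\Big[\;\cV\cong\bigoplus_i\cO_X(a_i)\;\Leftrightarrow\;\cV_Y\cong\bigoplus_i\cO_Y(a_i)\;\Big]
$$
is valid in each of the following situations:
\begin{enumerate}
\item[(a)] $X$ is a variety, $\dim X\ges3$, $H^1(\cO_X(t))=0$ for all $t\in\ZZ$, and $Y\in|\cO_X(d)|$ is an arbitrary divisor, $d\ges1$;
\item[(b)] $X=\PP^n$, with its usual polarization, and $Y$ is an arbitrary irreducible surface;
\item[(c)] $X\subset\PP^n$ is a complete intersection of codimension $c$, with the induced polarization, and $Y$ is an arbitrary subvariety of dimension at least $c+2$.
\end{enumerate}
\end{thmsplit}

In (b) and (c) nothing is assumed about the singularities, the normal sheaf or the cohomology of $Y$. It is even enough that $\cV_Y$ be filtered by line bundles which are numerically proportional to $\cO_Y(1)$ (cf.\ Theorem \ref{thm:any}). In particular, a bundle on $\PP^n$ splits if it is a direct sum of line bundles on some surface of Picard number one. On the other hand, we do not treat summands which are not proportional to the polarization, and we show that the bound $c+2$ is optimal only for $c\les1$.

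The triviality criterion is proved numerically, since the obstruction groups need not vanish. We measure the failure of sections to lift from $U_0$ by an integer, the \emph{defect}. Up to sign, it is the invariant of `coherent triples' used for line bundles in \cite{St}, where one studies its behaviour under tensor powers. For higher rank we use three further ingredients:
\begin{itemize}
\item a Riemann--Roch formula, which expresses the defect by local Chern numbers;
\item a positivity argument on three-dimensional subvarieties, which eliminates $c_1$ and $c_2$;
\item a change of sign among the exterior powers, which eliminates the higher Chern classes.
\end{itemize}
Neither the Frobenius morphism nor reduction modulo $p$ enters this proof.

The statements (b) and (c) rest on the rigidity of $\Tor$, in the spirit of Auslander \cite{Au} and Murthy \cite{Mu}. The idea of deducing freeness from rigidity and from the local cohomology of a tensor product is due to Huneke and Wiegand \cite{HW}; see also \cite{MNP,Ce}. We apply it to a big Cohen--Macaulay module on the cone over $Y$. Finitely generated graded ones need not exist (cf.\ \cite{An}). The two appendices state the facts about Riemann--Roch and big Cohen--Macaulay modules that we use, and the second one proves the required form of rigidity.

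Varieties are integral, $\ell$ denotes length, and a subscript on a sheaf denotes restriction.


\section{The general triviality principle}\label{sct:defect}

\begin{notation}\label{not:setup}
In this section $(A,\fm)$ is a complete Noetherian local ring with $\depth A\ges3$, and $f\in\fm$ is a non-zero-divisor. We put $U:=\Spec A\setminus\{\fm\}$ and $U_0:=U\cap\Spec(A/fA)$. Modules are finitely generated, and $\tilde N$ is the sheaf on $U$ defined by a module $N$.

We fix a vector bundle $\cV$ of rank $r$ on $U$, together with a trivialization of $\cV_{U_0}$. An \emph{associated bundle} is one obtained from $\cV$ and $\cO_U$ by direct sums, tensor products, duals and exterior powers. It inherits a trivialization along $U_0$.
\end{notation}

Let $P,P'$ be modules with a given identification $\tilde P=\tilde P'$, and let $\bar P,\bar P'$ be their images in $H^0(U,\tilde P)$. The \emph{index} is
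$$
[P:P']:=\ell\big(H^0_\fm(P)\big)-\ell\big(H^0_\fm(P')\big)
+\ell\big(\bar P/(\bar P\cap\bar P')\big)-\ell\big(\bar P'/(\bar P\cap\bar P')\big).
$$
One may replace $\bar P\cap\bar P'$ by any submodule of finite colength, so $[P:P'']=[P:P']+[P':P'']$. If the identification is induced by a homomorphism $u:P'\to P$, then $[P:P']=\ell(\Coker u)-\ell(\Ker u)$.

\begin{definition}\label{def:defect}
Let $\cW$ be an associated bundle of rank $\rho$, and $N$ a module without $f$-torsion. Choose a module $G$ without $f$-torsion such that $\tilde G=\cW\otimes\tilde N$. The trivialization identifies the sheaves of $G/fG$ and $(N/fN)^\rho$. The \emph{defect} is
$$
\theta(\cW,N):=\big[(N/fN)^\rho:G/fG\big].
$$
\end{definition}

This does not depend on $G$. Indeed, two choices contain a common submodule of finite colength. If $G'\subset G$ has a quotient $T$ of finite length, the snake lemma gives
$$[G/fG:G'/fG']=\ell(T/fT)-\ell\big(\Ker(f:T\to T)\big)=0.$$
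In particular, $\theta(\cO_U^\rho,N)=0$.

\begin{lemma}\label{lm:defect}
\leavevmode
\begin{enumerate}
\item[(i)] If $\theta(\cV,A)=0$, then $\cV$ is trivial.
\item[(ii)] Let $\fp$ be a prime with $f\notin\fp$ and $\dim A/\fp\ges3$. Let $B$ be the normalization of $A/\fp$, and $N$ a reflexive $B$-module. There is a constant $\lambda$ such that
$$\theta(\cW,N)\ges-\lambda\cdot\rk\cW\quad\text{for all associated bundles }\cW.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a module $N$ without $f$-torsion such that $\depth N\ges2$ and $H^1_\fm(N/fN)$ has finite length $\lambda$. Then $N/fN$ is a submodule of colength $\lambda$ in $\Gamma:=H^0(U,\tilde N/f\tilde N)$. Since $U$ is quasi-affine, $\cW$ is a subbundle of some $\cO_U^m$. Hence $G:=H^0(U,\cW\otimes\tilde N)$ is contained in $N^m$, so it is finitely generated and has no $f$-torsion. Moreover, $G/fG$ injects into $\Gamma^\rho$, where $\rho=\rk\cW$. Therefore
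\begin{equation}\label{eq:colength}
\theta(\cW,N)=\ell\big(\Coker(G/fG\to\Gamma^\rho)\big)-\lambda\rho.
\end{equation}

(i) For $N=A$ we have $\lambda=0$, because $\depth A/fA\ges2$. Let $M:=H^0(U,\cV)$. By \eqref{eq:colength}, $M/fM\cong(A/fA)^r$. Lifting a basis gives a surjection $A^r\to M$. As $M$ has no $f$-torsion, the kernel $K$ satisfies $K=fK$, so $K=0$.

(ii) The ring $B$ is a complete normal local domain, finite over $A$, and $N$ satisfies Serre's condition $S_2$. Thus $\depth N\ges2$, and the associated primes of $N/fN$ have height one in $B$, hence dimension at least two. By Grothendieck's finiteness theorem \cite[VIII.2.3]{SGA2}, $H^1_\fm(N/fN)$ has finite length. Now apply \eqref{eq:colength}.
\end{proof}

In order to compute the defect, we extend both the bundle and its trivialization over a modification of $\Spec A$.

\begin{lemma}\label{lm:model}
There is a projective morphism $\pi:X'\to\Spec A$, which is an isomorphism over $U$, such that $U$ is schematically dense in $X'$ and the following hold:
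\begin{enumerate}
\item[(i)] the divisor of $f$ on $X'$ is a sum $D+F$ of effective Cartier divisors, where $D\cap U=U_0$ and $F$ is supported in the closed fibre $X'_\fm$;
\item[(ii)] $\cV$ extends to a vector bundle $\cV'$ on $X'$, and the trivialization of $\cV_{U_0}$ extends to a trivialization of $\cV'_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M:=H^0(U,\cV)$ and $A_0:=A/fA$. We have seen that $M/fM$ has finite colength in $A_0^r$, so it contains $(JA_0)^{\oplus r}$ for some power $J$ of $\fm$. Let $M_1\subset M$ be the preimage of this submodule; then $\tilde M_1=\cV$. Let $X_1$ be the schematic closure of $U$ in the fibre product of the blow-up of $J$ with the Grassmannian of locally free, rank $r$ quotients of $M_1$. The ideal $J\cO_{X_1}$ is invertible, and the universal quotient $\cV_1$ on $X_1$ extends $\cV$.

Let $D_1\subset X_1$ be the schematic closure of $U_0$. A local generator of $J\cO_{X_1}$ is a non-zero-divisor on $D_1$, so $J\cO_{D_1}=(J\cO_{X_1})_{D_1}$. Thus $(\cV_1)_{D_1}$ and $(J\cO_{D_1})^{\oplus r}$ are two locally free quotients of $M_1\otimes\cO_{D_1}$. They agree on the schematically dense open set $U_0$, so they coincide. This means that $\cV_1\otimes(J\cO_{X_1})^{-1}$ extends $\cV$, and the given trivialization extends over $D_1$.

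Finally, let $X'$ be the blow-up of $X_1$ along $D_1$, let $D$ be the preimage of $D_1$, and let $\cV'$ be the pull-back of $\cV_1\otimes(J\cO_{X_1})^{-1}$. This does not change $U$, because $U_0$ is a Cartier divisor, and $U$ remains schematically dense. Hence $f$ is a non-zero-divisor on $X'$. It lies in the ideal of $D$, which gives (i).
\end{proof}

We fix such a model. Every associated bundle $\cW$ has a corresponding extension $\cW'$, trivialized along $D$. Chow groups are taken with rational coefficients. The dimension of a subvariety of $U$ is, by convention, that of its closure in $\Spec A$ (cf.\ Appendix \ref{sct:rr}).

\begin{definition}\label{def:pairing}
Let $\cP\subset\RR[c_1,\dots,c_r]$ be the ideal of polynomials without constant term, graded by $\deg c_i=i$. For $P\in\cP$ and $\beta\in\CH_*(X')$, the \emph{local Chern number} is
$$
\langle P,\beta\rangle:=-\deg\big(P(\cV')\cap(F\cdot\beta)\big).
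$$
Here $F\cdot\beta\in\CH_*(F)$, and the degree is taken over $A/\fm$.
\end{definition}

By the splitting principle, the components $\ch_j(\cW')$, $j\ges1$, of the Chern character of an associated bundle are given by universal elements of $\cP$. We denote these by $\ch_j(\cW)$.

\begin{proposition}\label{prop:rr}
\leavevmode
\begin{enumerate}
\item[(i)] The number $\langle P,\beta\rangle$ depends only on the restriction of $\beta$ to $U$. Thus it defines a pairing between $\cP$ and $\CH_*(U)$.
\item[(ii)] Let $P$ be homogeneous and $Z\subset U$ a subvariety. Then $\langle P,Z\rangle=0$ if $\dim Z\neq\deg P+1$, or if $Z\subset U_0$.
\item[(iii)] For $P,Q\in\cP$ and $\beta\in\CH_*(U)$, one has $\langle PQ,\beta\rangle=\langle P,Q(\cV)\cap\beta\rangle$.
\item[(iv)] Let $\tau_i(N)\in\CH_i(U)$ be the components of the Riemann--Roch class of $\tilde N$. For $\cW$ and $N$ as in Definition \ref{def:defect}, one has
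\begin{equation}\label{eq:rr}
\theta(\cW,N)=\sum_{j\ges1}\big\langle\ch_j(\cW),\tau_{j+1}(N)\big\rangle.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For $\gamma\in\CH_*(X'_\fm)$, the class $c_1(\cO(D))\cap\gamma$ is supported on $D$, where $\cV'$ is trivial. Since $\cO(F)\cong\cO(-D)$, we obtain
\begin{equation}\label{eq:kill}
P(\cV')\,c_1(\cO(D))\cap\gamma=P(\cV')\,c_1(\cO(F))\cap\gamma=0,\qquad\forall\,P\in\cP.
\end{equation}
Hence the pairing vanishes on the image of $\CH_*(X'_\fm)$, which is the kernel of the surjection $\CH_*(X')\to\CH_*(U)$.

(ii) The first assertion holds for dimensional reasons. If $Z\subset U_0$, then $\cV'$ is trivial on the closure of $Z$.

(iii) Chern classes commute with intersection by the Cartier divisor $F$.

(iv) Let $\cG$ be the quotient of $\pi^*N$ by the subsheaf of sections supported in $X'_\fm$. Then $f$ is a non-zero-divisor on $\cG$, and so are the local equations of $D$ and $F$. Put $\rho:=\rk\cW$. For a coherent sheaf $\cH$ on $X'$ whose restriction to $U$ is identified with $(\tilde N/f\tilde N)^\rho$, define
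$$
e(\cH):=\big[H^0(X',\cH):(N/fN)^\rho\big]+\sum_{i\ges1}(-1)^i\ell\big(H^i(X',\cH)\big).
$$
The lengths are finite because $\pi$ is an isomorphism over $U$. Consider the exact sequences
\begin{gather*}
0\to\cW'\otimes\cG\xrightarrow{\,f\,}\cW'\otimes\cG\to\cW'\otimes\cG_{D+F}\to0,\\
0\to\big(\cW'\otimes\cG(-D)\big)_F\to\cW'\otimes\cG_{D+F}\to\cG_D^{\,\rho}\to0.
\end{gather*}
On a module of finite length, the kernel and the cokernel of $f$ have the same length. So the first sequence, with $G=H^0(X',\cW'\otimes\cG)$, gives $e(\cW'\otimes\cG_{D+F})=-\theta(\cW,N)$. The second one then gives
$$
-\theta(\cW,N)=\chi\big(F,(\cW'\otimes\cG(-D))_F\big)+e(\cG_D^{\,\rho}).
$$
We subtract the same identity for $\cO_U^\rho$, whose defect is zero, and apply Theorem \ref{thm:fulton}:
$$
-\theta(\cW,N)=\deg\Big(\big(\ch(\cW')-\rho\big)\,\ch(\cO(-D))\,\td(\cO(F))^{-1}\cap\big(F\cdot\tau_{X'}(\cG)\big)\Big).
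$$
By \eqref{eq:kill}, the second and third factors can be replaced by $1$. Since $\tau_{X'}(\cG)$ restricts to $\tau_U(\tilde N)$, this is \eqref{eq:rr}.
\end{proof}


\section{Splitting along divisors: a numerical approach}\label{sct:divisors}

The dimension hypothesis is used only in the following statement, which is the core of the argument.

\begin{proposition}\label{prop:vanish}
In the situation of \ref{not:setup}, assume that all the irreducible components of $\Spec A$ have dimension at least four. Then $\langle P,\beta\rangle=0$ for all $P\in\cP$ and $\beta\in\CH_*(U)$.
\end{proposition}

\begin{proof}
For a subvariety $Z\subset U$ defined by a prime $\fp$, we denote by $B_Z$ the normalization of $A/\fp$. Its Riemann--Roch class is $[Z]$ plus terms of lower dimension.
\smallskip

\noindent\textit{Claim 1}\quad Let $P\in\cP$ have degree two. If $\langle P,T\rangle\ges0$ for all three-dimensional subvarieties $T$, then all these numbers vanish.

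Let $\fp$ be the prime defining $T$. By the hypothesis, and since $A$ is catenary, there is a prime $\fp'\subset\fp$ with $\dim A/\fp'=4$. Take $g\in\fp\setminus\fp'$. The divisor of $g$ on $U\cap\Spec(A/\fp')$ is an effective cycle $\sum m_iT_i$ in which $T$ occurs, and it is zero in $\CH_3(U)$. Hence $\sum m_i\langle P,T_i\rangle=0$, so every term vanishes.
\smallskip

\noindent\textit{Claim 2}\quad One has $\langle c_1,S\rangle=0$ for every two-dimensional subvariety $S$.

Put $\cL:=\det\cV$. Let $T\not\subset U_0$ be three-dimensional, and let $N$ be a reflexive $B_T$-module of rank one. By \eqref{eq:rr},
\begin{equation}\label{eq:quadratic}
\theta(\cL^m,N)=\frac{m^2}{2}\langle c_1^2,T\rangle+m\,\langle c_1,\tau_2(N)\rangle,\qquad m\in\ZZ.
\end{equation}
By Lemma \ref{lm:defect}(ii), this function of $m$ is bounded below, so $\langle c_1^2,T\rangle\ges0$. For $T\subset U_0$ the same number is zero. Claim 1 now shows that $\langle c_1^2,T\rangle=0$ for all $T$. Then \eqref{eq:quadratic} is linear in $m$ and bounded below, so $\langle c_1,\tau_2(N)\rangle=0$.

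Let $S$ be given; we may assume $S\not\subset U_0$. Choose a three-dimensional $T\supset S$, and a prime $\fq\subset B_T$ lying over the generic point of $S$. It has height one, so it is a reflexive module. We apply the previous conclusion to $N=B_T$ and $N=\fq$. The difference $\tau_2(B_T)-\tau_2(\fq)=\tau_2(B_T/\fq)$ is a positive multiple of $[S]$, which proves the claim.
\smallskip

Thus the pairing vanishes on cycles of dimension at most two. We continue by induction: let $j\ges2$, and assume that it vanishes on cycles of dimension at most $j$. Let $Z$ be a subvariety of dimension $j+1$. By Proposition \ref{prop:rr}(iii), $\langle P,Z\rangle=0$ for all $P$ in the ideal $\cP^2$. By Newton's formulas, every element of $\cP$ of degree $j$ is a multiple of $\ch_j(\cV)$ modulo $\cP^2$. So it remains to prove that $\langle\ch_j(\cV),Z\rangle=0$.
\smallskip

\noindent\textit{Claim 3}\quad One has $\langle\ch_j(\cW),Z\rangle\ges0$ for every associated bundle $\cW$.

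We may assume $Z\not\subset U_0$ and $\rho:=\rk\cW>0$. For $m\ges1$ we have
$$\ch_j(\cW^{\otimes m})\equiv m\rho^{m-1}\ch_j(\cW)\quad\text{modulo }\cP^2.$$
Formula \eqref{eq:rr}, the induction hypothesis and Lemma \ref{lm:defect}(ii) give
$$
m\rho^{m-1}\langle\ch_j(\cW),Z\rangle=\theta(\cW^{\otimes m},B_Z)\ges-\lambda\rho^m,
$$
with $\lambda$ independent of $m$. The claim follows by letting $m\to\infty$.
\smallskip

For $j=2$, Claims 1 and 3 complete the inductive step.
\smallskip

\noindent\textit{Claim 4}\quad For $j\ges3$, there is a real number $t>0$ such that $\sum_{k=0}^rt^k\ch_j(\Lambda^k\cV)\in\cP^2$.

Let $\varphi(s):=\log(1+e^s)$, and let $x_1,\dots,x_r$ be the formal Chern roots. For $t=e^s$, Taylor expansion gives
$$
\sum_{k=0}^rt^k\ch(\Lambda^k\cV)=\prod_{i=1}^r(1+e^{s+x_i})
=(1+t)^r\exp\Big(\sum_{l\ges1}\varphi^{(l)}(s)\ch_l(\cV)\Big).
$$
Modulo $\cP^2$, the component of degree $j$ is $(1+t)^r\varphi^{(j)}(s)\ch_j(\cV)$. The function $\varphi''(s)=e^s/(1+e^s)^2$ and all its derivatives tend to zero as $s\to\pm\infty$. Since $j-1\ges2$, Rolle's theorem applied to $\varphi^{(j-1)}$ shows that $\varphi^{(j)}$ has a real zero $s$. This proves the claim.
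\smallskip

For this value of $t$ we have $\sum_kt^k\langle\ch_j(\Lambda^k\cV),Z\rangle=0$. By Claim 3, all the terms are non-negative, so they all vanish. The term $k=1$ gives $\langle\ch_j(\cV),Z\rangle=0$.
\end{proof}

\begin{theorem}\label{thm:local}
Let $(A,\fm)$ be a Noetherian local ring with $\depth A\ges3$, such that all the irreducible components of $\Spec\hat A$ have dimension at least four. Let $f\in\fm$ be a non-zero-divisor. A vector bundle on the punctured spectrum of $A$ is trivial if and only if its restriction to the punctured spectrum of $A/fA$ is trivial.
\end{theorem}

\begin{proof}
The bundle $\cV$ is trivial if and only if the finite module $H^0(U,\cV)$ is free. The formation of this module commutes with the faithfully flat extension $A\to\hat A$, which preserves the depth and the non-zero-divisors. So we may assume that $A$ is complete. If $\cV_{U_0}$ is trivial, then \eqref{eq:rr} and Proposition \ref{prop:vanish} give $\theta(\cV,A)=0$, and Lemma \ref{lm:defect}(i) applies.
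\end{proof}

\begin{remark}\label{rmk:sharp}
(i) The theorem fails in dimension three. For $A=k[[x,y,z]]$, the kernel of $(x,y,z):\cO_U^3\to\cO_U$ is not trivial. It is trivial along $z=0$, like every vector bundle on the punctured spectrum of a two-dimensional regular local ring.

(ii) It fails in depth two, even for line bundles over normal rings of large dimension; see the examples in \cite[\S1]{BdJ}.

(iii) Claim 4 is false for $j=2$ and $r\ges2$, since $\varphi''>0$. This is why the second Chern class needs the separate argument of Claim 1.
\end{remark}

The next statement applies, for instance, when $X$ is flat over a smooth curve, $D$ is a fibre which is pure dimensional and $S_2$, and $Z$ has codimension at least three in $D$.

\begin{corollary}\label{cor:extend}
Let $X$ be an excellent scheme, $D\subset X$ an effective Cartier divisor, and $Z\subset D$ a closed subset. Assume that, for all $z\in Z$, one has $\depth\cO_{D,z}\ges2$ and the components of $\Spec\cO_{X,z}$ have dimension at least four. For a vector bundle $\cV$ on $X\setminus Z$, one has
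$$
[\;\cV\text{ extends to a vector bundle on }X\;\Leftrightarrow\;\cV_{D\setminus Z}\text{ extends to a vector bundle on }D\;].
$$
\end{corollary}

\begin{proof}
Suppose that $\cV_{D\setminus Z}$ extends to a vector bundle $\cV_0$ on $D$. Let $\cG$ be the direct image of $\cV$ on $X$. Over an affine open subset of $X$, the bundle $\cV$ embeds into a trivial one, and $\cO_X$ has depth at least three along $Z$. So $\cG$ is coherent.

Suppose that $\cG$ is not locally free, and let $z\in Z$ be a generic point of its non-free locus. Then $\cG$ is a vector bundle on the punctured spectrum $U$ of $\cO_{X,z}$. On $U\cap D$, the bundles $\cG_{U\cap D}$ and $\cV_0$ are isomorphic away from $Z$. The isomorphism extends because $\cO_D$ has depth at least two along $Z$. Hence $\cG_{U\cap D}$ is trivial. By Theorem \ref{thm:local}, $\cG_z=H^0(U,\cG)$ is free, a contradiction.
\end{proof}

From now on, projective schemes are defined over an algebraically closed field of arbitrary characteristic.

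\begin{theorem}\label{thm:divisor}
Let $X$ be a projective variety with $\dim X\ges3$, and $\cO_X(1)$ an ample line bundle such that $H^1(\cO_X(t))=0$ for all $t\in\ZZ$. Let $D\in|\cO_X(d)|$, $d\ges1$, be any divisor. For a vector bundle $\cV$ on $X$, one has
$$
\Big[\;\cV\cong\bigoplus_i\cO_X(a_i)\;\Leftrightarrow\;\cV_D\cong\bigoplus_i\cO_D(a_i)\;\Big].
$$
\end{theorem}

\begin{proof}
Let $R:=\bigoplus_{t\ges0}H^0(\cO_X(t))$, with irrelevant ideal $\fm$, and let $f\in R_d$ be an equation of $D$. The punctured cone $\Spec R\setminus\{\fm\}$ is the $\mathbb G_m$-torsor over $X$ defined by $\cO_X(1)$. Hence $H^0_\fm(R)=H^1_\fm(R)=0$ and $H^2_\fm(R)=\bigoplus_tH^1(\cO_X(t))=0$. So $R_\fm$ is an excellent domain of depth at least three and dimension at least four.

If $\cV_D\cong\bigoplus_i\cO_D(a_i)$, the pull-back of $\cV$ to the punctured cone is trivial along $f=0$. By Theorem \ref{thm:local}, the finite graded module $\bigoplus_{t\in\ZZ}H^0(\cV(t))$ is free at $\fm$, hence it is graded free. Thus $\cV$ is a direct sum of powers of $\cO_X(1)$. The exponents are the $a_i$, by the Krull--Schmidt theorem on an integral curve in $D$.
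\end{proof}

\begin{example}
Let $(S,H)$ be a polarized complex K3 surface, $X:=\PP^1\times S$, and $\cO_X(1):=\cO(1)\boxtimes H$. The K\"unneth formula gives $H^1(\cO_X(t))=0$ for all $t$, while $H^2(\cO_X)\neq0$. So the cone over $X$ has depth exactly three, and $H^1(\cO_D(d))\neq0$ for every $D\in|\cO_X(d)|$. Nevertheless, Theorem \ref{thm:divisor} applies to all these surfaces $D$, including the reducible and non-reduced ones.
\end{example}


\section{Splitting along arbitrary subvarieties: a homological approach}\label{sct:any}

An arbitrary subvariety cannot be reached by successive restrictions to Cartier divisors. When the ambient space is a complete intersection, we can replace the subvariety by a module of maximal depth supported on it. In this section modules need not be finitely generated.

\begin{notation}\label{not:ci}
Let $k$ be a field, $Q:=k[[x_1,\dots,x_n]]$, and let $A$ be the quotient of $Q$ by a regular sequence of length $c\ges0$. We put $d:=n-c=\dim A$ and assume $d\ges c+3$. As before, $U$ is the punctured spectrum of $(A,\fm)$. A \emph{test module} is a derived $\fm$-complete $A$-module $N$ (cf.\ Appendix \ref{sct:cm}) such that
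$$
H^i_\fm(N)=0\ \text{ for } i<c+3,\qquad H^{c+3}_\fm(N)\neq0.
$$
An extension of test modules is again a test module.
\end{notation}

\begin{lemma}\label{lm:tensor}
Let $N$ be a test module, $\cV$ a vector bundle on $U$, and $M:=H^0(U,\cV)$. Assume that $H^i(U,\cV\otimes\tilde N)=0$ for $1\les i\les c+1$. Then the natural map $M\otimes_AN\to H^0(U,\cV\otimes\tilde N)$ is an isomorphism.
\end{lemma}

\begin{proof}
Put $T:=\RG(M\Lot_AN)$ and $T_Q:=\RG(M\Lot_QN)$. The complex $M\Lot_AN$ has no cohomology in positive degrees, and it restricts to $\cV\otimes\tilde N$ on $U$. Hence the kernel and the cokernel of our map are $H^0(T)$ and $H^1(T)$, and the hypothesis says that
\begin{equation}\label{eq:T}
H^i(T)=0\quad\text{for }2\les i\les c+2.
\end{equation}
We have $M\Lot_QN=(M\Lot_QA)\Lot_AN$, and the Koszul resolution of $A$ shows that $\Tor_j^Q(M,A)$ is a sum of $\binom cj$ copies of $M$. So there is an exact triangle
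\begin{equation}\label{eq:triangle}
T'\to T_Q\to T,
\end{equation}
in which $T'$ is a successive extension of finitely many complexes $T[j]$, with $1\les j\les c$. By \eqref{eq:T}, it follows that $H^2(T_Q)=0$.
\smallskip

\noindent\textit{Claim}\quad One has $H^i(T_Q)=0$ for all $i\les2$.

Note that $T_Q=\RG(M)\Lot_QN$. Let $C$ be the truncation of $\RG(M)$ in degrees less than $d$. The module $M$ is finite, of depth at least two, and locally free on $U$. By local duality over the Gorenstein ring $A$, the cohomology of $C$ has finite length; it lies in degrees $2,\dots,d-1$.

Put $h:=n-(c+3)=d-3$. By \eqref{eq:koszul}, the functors $\Tor_i^Q(-,N)$ with $i>h$ vanish on modules of finite length, hence also on $H^d_\fm(M)$, which is a union of such modules. So $H^d_\fm(M)[-d]\Lot_QN$ has cohomology only in degrees at least three. It follows that
$$H^i(T_Q)=H^i(C\Lot_QN)\quad\text{for }i\les2.$$
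Suppose $C\neq0$, and let $a$ be its lowest cohomological degree. Then $a-h\les2\les a$, and Proposition \ref{prop:rigid} gives $H^2(C\Lot_QN)\neq0$, a contradiction. Thus $C=0$, which proves the claim.
\smallskip

By the claim and \eqref{eq:triangle}, for $p\les1$ the group $H^p(T)$ injects into $H^{p+1}(T')$. The latter vanishes if $H^i(T)=0$ for $p+2\les i\les p+c+1$. For $p=0$ and $p=1$, this holds by \eqref{eq:T}.
\end{proof}

\begin{theorem}\label{thm:ci}
Let $A$ be a Noetherian local ring whose completion is as in \ref{not:ci}, and let $B$ be a finite $A$-algebra with $\dim B\ges c+3$. Let $\cV$ be a vector bundle on the punctured spectrum $U$ of $A$. If the pull-back of $\cV$ to $U\times_A\Spec B$ is a successive extension of trivial line bundles, then $\cV$ is trivial.
\end{theorem}

\begin{proof}
As in Theorem \ref{thm:local}, we may assume that $A$ is complete. After passing to a quotient, $B$ is a complete local domain of dimension $c+3$. By Theorem \ref{thm:hochster}, there is a $B$-module $N$ which is a test module over $A$ and satisfies $N\neq\fm N$. Note that $H^0(U,\tilde N)=N$ and $H^i(U,\tilde N)=0$ for $1\les i\les c+1$.

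The sheaves $\cV\otimes\tilde N$ and $\cV^\vee\otimes\cV\otimes\tilde N$ are successive extensions of copies of $\tilde N$. So their cohomology vanishes in degrees $1,\dots,c+1$. Moreover, $N':=H^0(U,\cV\otimes\tilde N)$ is a successive extension of copies of $N$, hence a test module.

Let $M:=H^0(U,\cV)$. Then $H^0(U,\cV^\vee)=M^\vee$ and $H^0(U,\cV^\vee\otimes\cV)=\End(M)$. We apply Lemma \ref{lm:tensor} to the pairs $(\cV,N)$, $(\cV^\vee,N')$ and $(\cV^\vee\otimes\cV,N)$. The first two applications show that the composition
$$
M^\vee\otimes M\otimes N\longrightarrow\End(M)\otimes N\longrightarrow H^0(U,\cV^\vee\otimes\cV\otimes\tilde N)
$$
is bijective, and the third shows that the second arrow is bijective. Hence the cokernel $K$ of $M^\vee\otimes M\to\End(M)$ satisfies $K\otimes N=0$. Since $K$ is finitely generated and $N\neq\fm N$, we get $K=0$. So the identity of $M$ factors through a free module, and $M$ is free.
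\end{proof}

\begin{theorem}\label{thm:any}
Let $X\subset\PP^n$ be a complete intersection of codimension $c\ges0$, and let $\psi:Y\to X$ be a finite morphism from a variety of dimension at least $c+2$. Let $\cV$ be a vector bundle on $X$. Assume that $\psi^*\cV$ is a successive extension of line bundles $\cL_i$, each of them numerically equivalent to a rational multiple of $\cO_Y(1):=\psi^*\cO_X(1)$. Then $\cV$ is a direct sum of powers of $\cO_X(1)$.
\end{theorem}

\begin{proof}
Choose integers $m\ges1$ and $b_i$ such that the line bundles $\cL_i^m(-b_i)$ are numerically trivial.

Assume first that they are torsion. Let $R$ be the homogeneous coordinate ring of $X$, with irrelevant ideal $\fm$. The ring $R_Y:=\bigoplus_{t\ges0}H^0(\cO_Y(t))$ is finite over $R$, and has dimension at least $c+3$. On the punctured cone over $Y$, the $\cL_i$ become torsion, so they are trivialized by a finite surjective cover. By Zariski's main theorem, this cover extends to a finite $R_Y$-algebra $B$. Theorem \ref{thm:ci}, applied to $R_\fm$ and $B_\fm$, shows that $\bigoplus_tH^0(\cV(t))$ is free at $\fm$. Hence it is graded free, as required.

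In general, we spread out all the data over a finitely generated subring $\Lambda$ of the ground field. After localizing $\Lambda$, we may assume that the families are flat, the fibres of $X$ are complete intersections, those of $Y$ are geometrically integral, and the $\cL_i^m(-b_i)$ are numerically trivial on each fibre. A closed point $s\in\Spec\Lambda$ has finite residue field, so numerically trivial line bundles on $Y_s$ are torsion. By the first case, and because freeness descends under field extensions, there is an isomorphism $\bigoplus_i\cO_{X_s}(a_i)\to\cV_s$.

Since $X_s$ is a complete intersection of dimension at least two, $H^1(\cV_s(t))=0$ for all $t$. By cohomology and base change, the isomorphism lifts to a homomorphism over a neighbourhood of $s$. By properness, the lift is an isomorphism over a smaller neighbourhood, in particular on the generic fibre.
\end{proof}

This proves parts (b) and (c) of the splitting criteria in the introduction; the exponents agree as in Theorem \ref{thm:divisor}.

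\begin{example}
The bound $c+2$ cannot be lowered for $c=0,1$. Every vector bundle on $\PP^n$ splits along a line. The tautological bundle on the quadric $\mathrm{Gr}(2,4)\subset\PP^5$ is indecomposable, but it restricts to $\cO\oplus\cO(-1)$ on the plane of subspaces which contain a fixed non-zero vector.
\end{example}

For rank two bundles, the criterion has a simple geometric form.

\begin{corollary}
Let $\cV$ be a vector bundle of rank two on $\PP^n$. If $\PP(\cV)$ admits a non-constant morphism to a projective variety with a fibre of dimension at least two, then $\cV$ splits.
\end{corollary}

\begin{proof}
Let $\xi$ be the class of the tautological quotient on $\PP(\cV)$, and $\eta$ the pull-back of the hyperplane class. An ample class on the target pulls back to $a\xi+b\eta\neq0$. If $a=0$, the morphism contracts only the rulings, and its fibres have dimension one. So $a\neq0$.

Let $Y$ be an irreducible surface contained in a fibre. It contains no ruling, so $Y\to\PP^n$ is finite, and $\xi$ is numerically equivalent to $-(b/a)\eta$ on $Y$. Thus the tautological sequence presents $\cV_Y$ as an extension of two line bundles numerically proportional to $\cO_Y(1)$. Theorem \ref{thm:any} applies.
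\end{proof}


\appendix

\section{About the Riemann--Roch theorem over a regular base}\label{sct:rr}

A complete Noetherian local ring $A$ is a quotient of a regular local ring $S$. So the schemes of Section \ref{sct:defect} are quasi-projective over a regular base, and Chow groups, Chern classes and intersections with Cartier divisors are defined for them, with the usual properties (cf.\ \cite[\S20.1]{Fu}). We shift the relative dimension used there by $\dim S$. A subvariety of the closed fibre then has its usual dimension, and the subvariety of $U$ defined by a prime $\fp$ has dimension $\dim A/\fp$.

\begin{theorem}[{\cite[Theorem 18.3 and \S20.1]{Fu}; see also \cite{Ro}}]\label{thm:fulton}
For quasi-projective $S$-schemes $Z$, there are homomorphisms $\tau_Z$ from the Grothendieck group of coherent sheaves on $Z$ to the rational Chow group $\CH_*(Z)$, with the following properties.
\begin{enumerate}
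\item[(i)] They commute with projective push-forward and with restriction to open subschemes.
\item[(ii)] For a vector bundle $\cW$, one has $\tau_Z(\cW\otimes\cG)=\ch(\cW)\cap\tau_Z(\cG)$.
\item[(iii)] If $F\subset Z$ is an effective Cartier divisor whose local equations are non-zero-divisors on $\cG$, then $\tau_F(\cG_F)=\td(\cO(F))^{-1}\cap\big(F\cdot\tau_Z(\cG)\big)$.
\item[(iv)] If the support of $\cG$ has dimension $e$, then $\tau_Z(\cG)$ is the $e$-cycle of $\cG$ plus terms of lower dimension.
\end{enumerate}
\end{theorem}

In particular, if $F$ is projective over an Artinian quotient of $A$, then $\chi(F,\cG)=\deg\tau_F(\cG)$, where $\chi$ is the alternating sum of the lengths of the cohomology groups.


\section{About big Cohen--Macaulay modules and rigidity}\label{sct:cm}

\begin{theorem}[{Hochster \cite{Hoc}; see \cite[Theorem 8.4.2, Corollary 8.5.3]{BH}}]\label{thm:hochster}
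Let $(B,\mathfrak n)$ be a Noetherian local ring containing a field. There is an $\mathfrak n$-adically complete $B$-module $N$, with $N\neq\mathfrak nN$, on which every system of parameters is a regular sequence. In particular, $H^i_{\mathfrak n}(N)\neq0$ if and only if $i=\dim B$.
\end{theorem}

We use the following properties of derived complete modules over a local ring $(Q,\fm)$ (cf.\ \cite[Tag 091N]{St}). They include the $\fm$-adically complete modules, and they are stable under kernels, cokernels and extensions. They satisfy Nakayama's lemma: if $H$ is derived complete and $H=xH$ for some $x\in\fm$, then $H=0$.

Now let $Q:=k[[x_1,\dots,x_n]]$. Let $N$ be any $Q$-module whose lowest non-zero local cohomology group is $H^{n-h}_\fm(N)$. Depth can be computed either by local cohomology or by Koszul homology, without finiteness assumptions (cf.\ \cite[Theorem 2.1]{FI}). Therefore
\begin{equation}\label{eq:koszul}
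\Tor_h^Q(k,N)\neq0,\qquad\Tor_i^Q(k,N)=0\ \text{ for }i>h.
\end{equation}
The next statement adapts the classical proof of the rigidity of $\Tor$, by reduction to the diagonal (cf.\ \cite{Au}), to complexes and complete modules.

\begin{proposition}\label{prop:rigid}
Let $N$ be a derived complete $Q$-module satisfying \eqref{eq:koszul}. Let $C$ be a bounded complex of $Q$-modules with non-zero cohomology of finite length, and let $a$ be the least integer with $H^a(C)\neq0$. Then
$$
H^i(C\Lot_QN)\neq0\quad\text{for all }a-h\les i\les a.
$$
\end{proposition}

\begin{proof}
By \eqref{eq:koszul}, on modules of finite length the functors $\Tor_i^Q(-,N)$ vanish for $i>h$, and $\Tor_h^Q(-,N)$ is left exact. Since $H^a(C)$ contains a copy of $k$, we obtain
\begin{equation}\label{eq:lowest}
H^{a-h}(C\Lot_QN)=\Tor_h^Q(H^a(C),N)\neq0.
\end{equation}
The cohomology of $C$ has finite length, so the derived tensor product may be computed over $k[x_1,\dots,x_n]$. Put $z_l:=x_l\otimes1-1\otimes x_l$, and let $K_l$ be the Koszul complex of $z_1,\dots,z_l$ on $K_0:=C\otimes_kN$. The resolution of the diagonal shows that $K_n$ computes $C\Lot_QN$. There are exact sequences
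\begin{equation}\label{eq:step}
0\to H^i(K_{l-1})/z_lH^i(K_{l-1})\to H^i(K_l)\to\Ker\big(z_l\mid H^{i+1}(K_{l-1})\big)\to0.
\end{equation}

Let $Q$ act through the factor $N$. Then $H^i(K_0)$ is a finite sum of copies of $N$, on which the $x_m\otimes1$ act nilpotently. By induction, every $H^i(K_l)$ is derived complete, and the $x_m\otimes1$ act nilpotently on it. Suppose that $z_l$ is surjective on $H:=H^i(K_{l-1})$. Then it is both surjective and nilpotent on $H/(1\otimes x_l)H$. So this quotient is zero, and $H=0$ by Nakayama's lemma.

Let $\Sigma_l:=\{i\mid H^i(K_l)\neq0\}$. The previous paragraph and \eqref{eq:step} give
$$
\Sigma_{l-1}\subset\Sigma_l\subset\Sigma_{l-1}\cup(\Sigma_{l-1}-1).
$$
Thus the numbers $\min\Sigma_l$ all belong to $\Sigma_n$, and they drop by at most one at each step. The first of them is $a$, and the last is at most $a-h$, by \eqref{eq:lowest}. Hence $\Sigma_n$ contains every integer between $a-h$ and $a$.
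\end{proof}


\end{document}
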